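\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bXp}{\mathbf{X}^+}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\irr}{{\mathrm{irr}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cob}{\mathbf{Cob}_2}
\newcommand{\QH}{\mathbf{QH}}
\newcommand{\simto}{\overset{\sim}{\to}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cok}{cok}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
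\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[The multiplicative Moore--Tachikawa conjecture]{The Grothendieck resolution and the multiplicative Moore--Tachikawa conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
B\u{a}libanu and Mayrand have formulated a multiplicative version of the Moore--Tachikawa conjecture. It predicts that the Steinberg section of a simply connected complex semisimple group gives rise to a two-dimensional topological field theory with values in quasi-Hamiltonian varieties. We prove this conjecture in all types. We also find generators for the coordinate rings of the varieties attached to spheres with holes, and we show that these varieties have canonical Gorenstein singularities.
\end{abstract}

\maketitle

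\section{Introduction}
\label{sect:intro}

\subsection{Main result}

Let $G$ be a simply connected complex semisimple group of rank $r$. Moore and Tachikawa~\cite{mt} predicted that there is a two-dimensional topological field theory that attaches to a surface with $b$ boundary circles a Hamiltonian $G^b$-variety. Sewing of surfaces should correspond to Hamiltonian reduction, and the disc should correspond to the product of $G$ with a Kostant slice.

B\u{a}libanu and Mayrand~\cite{bm} formulated a \emph{multiplicative} version of this conjecture. In it, moment maps take values in the group, as in the quasi-Hamiltonian geometry of~\cite{amm,akm}, and the Kostant slice is replaced by the Steinberg section $\Sigma \subset G$. They constructed smooth quasi-Hamiltonian varieties, the \emph{open multiplicative Moore--Tachikawa varieties}, that should be dense in the values of the theory on spheres with holes. These varieties only see regular elements of $G$. For instance, the one attached to the cylinder is $G \times G_\reg$, whereas a field theory must send the cylinder to the double $G \times G$. One is thus led to pass to affinizations, and two problems arise: to show that the rings of functions are finitely generated, and to show that they obey the sewing law.

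We solve both problems. Let $\Cob$ be the category of oriented two-dimensional cobordisms. Let $\QH$ be the category whose objects are semisimple groups, and whose morphisms are affine quasi-Hamiltonian schemes of finite type, composed by reduction. (Precise definitions are given in Section~\ref{sect:notation}.)

\begin{thm}\label{thm:intro-main}
There is a symmetric monoidal functor
\[
\eta_G: \Cob \to \QH
\]
that sends the circle to $G$ and the disc to $G \times \Sigma$. Its value on a sphere with holes is the affinization of the corresponding open multiplicative Moore--Tachikawa variety. Its value on any connected surface is an irreducible affine variety whose quasi-Hamiltonian structure is nondegenerate on a dense open subset.
\end{thm}

\subsection{Comparison with the additive case}

For the original conjecture, the open varieties were constructed by Ginzburg--Kazhdan~\cite{gk} and by Bielawski~\cite{bie}. Ginzburg and Kazhdan reduced that conjecture to a finite generation statement. Braverman, Finkelberg, and Nakajima~\cite{bfn2} realized the rings in question by means of the regular perverse sheaf on the affine Grassmannian of the dual group. In type~$A$, they obtained finite generation by identifying these rings with Coulomb branches.

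We do not know of such a sheaf-theoretic description in the multiplicative case, and we make no use of the additive theory. We do borrow two ideas from work on the affine Grassmannian. One is to filter a ring by dominant weights and study leading terms, as in the proof of finite generation for Coulomb branches in~\cite{bfn1}. The other is to reduce to semisimple rank one by working at the generic points of the root divisors, as in~\cite{bfm,bfn1}.

In our setting, leading terms are sections of line bundles on a fiber product of copies of the Grothendieck resolution of $G$. The main difficulty is to show that every admissible section occurs as a leading term. On the affine Grassmannian, statements of this kind come from parity vanishing. We show instead that the obstruction to lifting a section lies in a local cohomology module that is detected in semisimple rank one. There, a lift can be written down by Lagrange interpolation.

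\subsection{Generators and singularities}

The analysis of leading terms gives rather precise information in genus zero. For simplicity, we state it here when all boundary circles are outgoing.

\begin{thm}\label{thm:intro-sing}
Let $Y$ be the value of $\eta_G$ on a sphere with $b \ge 1$ outgoing boundary circles.
\begin{enumerate}
\item The ring $\C[Y]$ is generated by the functions pulled back along the moment map, together with one copy of $V^{\boxtimes b}$ for each fundamental representation $V$ of $G$.\label{it:gen}
\item The variety $Y$ is normal and Gorenstein of dimension $b \dim G - (b-2)r$, and it has canonical singularities. Its $2$-form extends to a regular form on every resolution of singularities.\label{it:sing}
\end{enumerate}
\end{thm}

Part~\eqref{it:sing} is the quasi-Hamiltonian counterpart of having symplectic singularities; compare Bellamy's theorem on Coulomb branches~\cite{bel}. We do not study the singularities in positive genus.

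\subsection{Relationship to the work of Crooks--Mayrand}

Crooks and Mayrand~\cite{cm1} (see also~\cite{cm2}) showed that the open varieties form a field theory with values in a category of $1$-shifted Lagrangian correspondences, in both the additive and the multiplicative case. In the multiplicative theory, the circle is sent to the restriction of the double to $G_\reg$. They also affinize the additive theory, obtaining affine schemes that are not asserted to be of finite type. Their affinization theorem concerns symplectic groupoids, so it does not apply to the double.

From~\cite{bm,cm1,cm2} we use only the quasi-Hamiltonian structure on the open varieties, which is recalled in~\S\ref{ss:open}.

\subsection{Contents of the paper}

In Section~\ref{sect:notation}, we fix conventions and define the open varieties. Section~\ref{sect:eigen} treats the line bundles in which leading terms take their values. In Section~\ref{sect:leading}, we show that every leading term can be lifted, and we deduce finite generation. The sewing law and Theorem~\ref{thm:intro-main} are established in Section~\ref{sect:main}. Singularities are the subject of Section~\ref{sect:sing}.

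\section{Notation and preliminaries}
\label{sect:notation}

\subsection{Groups and weights}

All schemes are over $\C$. Fix a Borel subgroup $B \subset G$ with unipotent radical $U$, and a maximal torus $T \subset B$. The roots of $B$ are the positive roots. Let $W$ be the Weyl group, with longest element $w_0$. Let $\bX \supset \bXp$ be the sets of weights and dominant weights, equipped with the dominance order $\le$, and let $\varpi_1, \ldots, \varpi_r$ be the fundamental weights. We write $e^\nu \in \C[T]$ for the character $\nu$, and $V(\lambda)$ for the irreducible representation of highest weight $\lambda$.

For $\lambda \in \bXp$, let $W_\lambda$ be its stabilizer, and put
\[
R = \C[T]^W, \qquad R_\lambda = \C[T]^{W_\lambda}, \qquad
\delta_\lambda = \prod_{\alpha > 0} (1 - e^{-\alpha})^{\la \lambda, \alpha^\vee\ra}.
\]
Both $e^\lambda$ and $\delta_\lambda$ lie in $R_\lambda$, and $\delta_{\lambda+\mu} = \delta_\lambda\delta_\mu$. The variety $\fc = \Spec R$ is an affine space, and $R_\lambda$ is the tensor product of a polynomial ring and a Laurent polynomial ring~\cite{st2}. In particular, $R_\lambda$ is factorial, and the extensions $R \subset R_\lambda \subset \C[T]$ are finite and faithfully flat.

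A \emph{root divisor} is an irreducible component $D$ of $\{e^\alpha = 1\} \subset T$ for some positive root $\alpha$. The root $\alpha$ is determined by $D$, and the reflection $s_\alpha$ fixes $D$ pointwise. Let $\cO_D$ be the local ring of $T$ at the generic point of $D$. For a nonzero element $\gamma$ of the root lattice,
\begin{equation}\label{eqn:val}
\text{$1 - e^\gamma$ is a uniformizer of $\cO_D$ if $\gamma \in \Z\alpha$, and a unit otherwise.}
\end{equation}
The prime ideals of $R$ lying below root divisors will be called \emph{root primes}. The complement of the root divisors is denoted by $T_\reg$.

\subsection{Regular centralizers and the Grothendieck resolution}

We recall some standard facts; see~\cite{st1}, and~\cite[\S2]{ngo} for the analogous discussion for Lie algebras. The adjoint quotient $G_\reg \to \fc$ is smooth, and each of its fibers is a single conjugacy class. The complement of $G_\reg$ has codimension~$3$. Let $h: \fc \to G_\reg$ be the Steinberg section, with image $\Sigma$. Its centralizer $J \subset G \times \fc$ is a smooth commutative affine group scheme over $\fc$, and the map
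\[
G \times \fc \to G_\reg, \qquad (g,c) \mapsto g\,h(c)\,g^{-1},
\]
is a $J$-torsor. Note that $h$ is itself a section of $J$.

Base change along $T \to \fc$ is indicated by a subscript $T$, and we write $h(t)$ for the value of $h$ at the image of $t \in T$. Let $\cB = G/B$, and let
\[
\tG = \{ (x,B') \in G \times \cB \mid x \in B' \} \cong G \times^B B
\]
be the Grothendieck resolution. Its canonical bundle is trivial. The natural map $\tau: \tG \to T$ is smooth with irreducible fibers. It identifies the preimage $\tG_\reg$ of $G_\reg$ with $G_\reg \times_\fc T$, and $\tG_\reg$ contains $\tau^{-1}(T_\reg)$.

In particular, for each $t \in T$ there is a unique Borel subgroup $B_t \ni h(t)$ with $\tau(h(t),B_t) = t$. It contains the centralizer of $h(t)$. Projecting $B_t$ onto its reductive quotient, we obtain a homomorphism of group schemes over $T$,
\[
j: J_T \to T \times T.
\]
It sends $h(t)$ to $t$, and it is an isomorphism over $T_\reg$.

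\subsection{Quasi-Hamiltonian schemes}

Let $H$ be a semisimple group with a nondegenerate invariant symmetric form on its Lie algebra. By a \emph{quasi-Hamiltonian $H$-scheme} we mean an $H$-scheme with an invariant skew-symmetric biderivation $\{-,-\}$ and an equivariant morphism $\Phi$ to $H$, subject to the axioms of a Hamiltonian quasi-Poisson space~\cite[\S2]{akm}. It is \emph{nondegenerate} if it is smooth and the bracket corresponds, as in~\cite[Theorem~10.3]{akm}, to a quasi-Hamiltonian $2$-form $\omega$ in the sense of~\cite{amm}. We write $\bar H$ for $H$ with the opposite form. Replacing $H$ by $\bar H$ amounts to inverting the moment map.

Let $\Spec C$ be a quasi-Hamiltonian $(\bar H \times H \times H')$-scheme of finite type, with moment map $(\Phi_-,\Phi_+,\Phi')$, and let $I \subset C$ be the ideal defined by $\Phi_- = \Phi_+$. The \emph{reduction} of $\Spec C$ is $\Spec (C/I)^H$, where $H$ acts diagonally. It is a quasi-Hamiltonian $H'$-scheme of finite type, whose bracket is computed on $H$-invariant lifts. In the language of~\cite[\S\S5--6]{akm}, we fuse the first two factors and then reduce at the identity.

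The objects of $\QH$ are groups $H$ as above. A morphism $H_1 \to H_2$ is an isomorphism class of affine quasi-Hamiltonian $(\bar H_1 \times H_2)$-schemes of finite type. The composite of $\Spec C: H_1 \to H_2$ and $\Spec C': H_2 \to H_3$ is the reduction
\[
\Spec\, (C \otimes_{\C[H_2]} C')^{H_2}.
\]
Because taking invariants is exact, successive reductions can be performed in any order. The identity of $H$ is the double $H \times H$, and the monoidal structure is given by direct products. We fix a form on the Lie algebra of $G$ once and for all.

The following standard observation will be used to identify brackets on reductions.

\begin{lem}\label{lem:bracket}
Let $(M,\omega)$ and $(M',\omega')$ be nondegenerate quasi-Hamiltonian varieties for $\bar H \times H \times H'$ and for $H'$. Assume that the reduced locus $N = \{\Phi_- = \Phi_+\} \subset M$ is smooth. Let $q: N \to M'$ be a smooth $H'$-equivariant map, compatible with moment maps, such that $q^*\omega' = \omega|_N$. If $F_1, F_2$ are $H$-invariant functions on $M$ with $F_i|_N = q^*f_i$, then $\{F_1,F_2\}|_N = q^*\{f_1,f_2\}$.
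\end{lem}
\begin{proof}
Fuse the first two factors. This changes neither $\omega|_N$ nor the bracket of $H$-invariant functions, and $N$ becomes a fiber of the $H$-component of the moment map $\Phi$. Let $\rho$ be the infinitesimal action. By~\cite[\S10]{akm} (see also~\cite[\S3]{bc}), the vector field $\xi_F = \{F,-\}$ is characterized pointwise by two equations of the form
\[
d\Phi(\xi_F) = a(\rho^*dF), \qquad \iota_{\xi_F}\omega = dF - \Phi^*a'(\rho^*dF).
\]
Here $a$ and $a'$ are fixed bundle maps over the group $H \times H'$ that respect its decomposition into factors. For $F = F_1$, the $H$-component of $\rho^*dF$ vanishes. Hence $\xi_{F_1}$ is tangent to $N$. Restricting both equations to $N$, we see that $dq(\xi_{F_1})$ satisfies the equations that characterize $\xi_{f_1}$.
\end{proof}

\subsection{The open Moore--Tachikawa varieties}
\label{ss:open}

Let $\eps = (\eps_1, \ldots, \eps_b)$ be a possibly empty sequence of signs $\pm 1$. We call its entries \emph{legs}; outgoing circles have sign $+$, and incoming circles have sign $-$. Let $X_\eps$ be the fiber product over $\fc$ of $b$ copies of $G_\reg$. Then $G^b \times \fc \to X_\eps$ is a $J^b$-torsor. Pushing it out along $(z_i) \mapsto \prod z_i^{\eps_i}$, we obtain a $J$-torsor
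\[
\Phi: M_\eps \to X_\eps.
\]
Thus, $M_\eps$ is the quotient of $G^b \times J$ by the relation $((g_iz_i), y) \sim ((g_i), y\prod z_i^{\eps_i})$, and $\Phi_i = g_ihg_i^{-1}$. It is smooth over $\fc$, irreducible, and quasi-affine. If $b \ge 1$, it is also the quotient of $G^b \times \fc$ by the kernel of $J^b \to J$. We put
\[
A_\eps = \C[M_\eps], \qquad Y_\eps = \Spec A_\eps.
\]
The subscript $\eps$ will often be dropped. Concatenation of sequences corresponds to the contracted product of torsors:
\begin{equation}\label{eqn:concat}
M_{\eps\eps'} \cong (M_\eps \times_\fc M_{\eps'})/J,
\end{equation}
where $J$ acts antidiagonally.

Regard the double $G \times G$ as a groupoid in which $(g,x)$ is an arrow from $x$ to $gxg^{-1}$. Its $2$-form $\omega_{\mathrm{D}}$ is multiplicative~\cite{xu}. It follows that the form
\begin{equation}\label{eqn:form}
\sum_i \eps_i\, (g_i,h)^*\omega_{\mathrm{D}} + (y,h)^*\omega_{\mathrm{D}}
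\end{equation}
on $G^b \times J$ descends to a form $\omega_\eps$ on $M_\eps$. We will use the following fact: \emph{the triple $(M_\eps,\omega_\eps,\Phi)$ is a nondegenerate quasi-Hamiltonian variety}, for the product of one copy of $G$ for each outgoing leg and one copy of $\bar G$ for each incoming leg. See~\cite{bm}, and~\cite[Main Theorem~1]{cm1} and~\cite[Proposition~3.3]{cm2} for arbitrary signs. The action, the bracket, and the moment map are given by operations on global functions, so $Y_\eps$ is a quasi-Hamiltonian scheme, a priori not of finite type.

We have $Y_\varnothing = J$ and $Y_\pm \cong G \times \Sigma$. The map $(g_1,g_2,c) \mapsto (g_2g_1^{-1}, g_1h(c)g_1^{-1})$ identifies $M_{(-,+)}$ with $G \times G_\reg$, and by multiplicativity it identifies $\omega_{(-,+)}$ with $\omega_{\mathrm{D}}$. Therefore,
\begin{equation}\label{eqn:cylinder}
\text{$Y_{(-,+)}$ is the double of $G$.}
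\end{equation}

\section{Eigenfunctions and line bundles}
\label{sect:eigen}

The section $h$ of $J$ acts on $M$. In this section, we identify the eigenfunctions of this action with sections of line bundles, and we prove the cohomological facts about these line bundles on which the rest of the paper depends.

\subsection{Weight components}
\label{ss:weights}

Let $\theta$ be the automorphism of $\Phi_*\cO_M$ given by the action of $h$. Over $T_\reg$, the map $j$ makes $M_T \to X_T$ into a $T$-torsor. A function $f$ on $M_T$, or on the preimage of an open subset of $X$, is therefore a finite sum
\[
f = \sum_{\nu \in \bX} f_\nu, \qquad \theta f_\nu = e^\nu f_\nu,
\]
where the \emph{components} $f_\nu$ are regular over $T_\reg$, but may have poles along the root divisors. Since the $e^\nu$ are distinct, we have $\theta f = e^\nu f$ if and only if $f = f_\nu$. By density, this holds if and only if $f$ transforms under $J_T$ by the character $\nu \circ j$. The group $W$ acts on $M_T$ through $T$, and if $f$ is pulled back from $M$, then $w(f_\nu) = f_{w\nu}$.

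The same reasoning, applied to the $J^b$-torsor $G^b \times \fc$, shows that for $b \ge 1$,
\begin{equation}\label{eqn:A-explicit}
A = \{ f \in \C[G^b] \otimes R \mid \text{$f(g_1, \ldots, g_ih^{\eps_i}, \ldots, g_b)$ is independent of $i$} \}.
\end{equation}

For $\lambda \in \bXp$, define a sheaf on $X$ and its module of global sections by
\[
\cE_\lambda = \ker\big(\theta - e^\lambda: \Phi_*\cO_M \otimes_R R_\lambda \to \Phi_*\cO_M \otimes_R R_\lambda\big),
\qquad
E_\lambda = \Gamma(X,\cE_\lambda).
\]
We write $E^\eps_\lambda$ when the sequence of signs matters. Put $V^+_\lambda = V(\lambda)$ and $V^-_\lambda = V(\lambda)^*$, and let $V^\eps_\lambda = V^{\eps_1}_\lambda \boxtimes \cdots \boxtimes V^{\eps_b}_\lambda$.

\begin{lem}\label{lem:eigenvector}
The kernel of $h^{\pm 1} - e^\lambda$ on $V^\pm_\lambda \otimes R_\lambda$ is free of rank one. If $v^\pm_\lambda$ is a generator, then for every $t \in T$, the vector $v^+_\lambda(t)$ spans the $B_t$-stable line of $V^+_\lambda$, and $v^-_\lambda(t)$ spans the $B_{w_0t}$-stable line of $V^-_\lambda$.
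\end{lem}
\begin{proof}
The kernel is reflexive of rank one, and $R_\lambda$ is factorial, so the kernel is free. Its formation commutes with the flat extension $R_\lambda \subset \C[T]$. Over $T$, the indicated lines form a subbundle on which $h^{\pm 1}$ acts by $e^\lambda$. This subbundle must be the whole kernel.
\end{proof}

We choose these generators for the fundamental weights, and define them for other weights by taking Cartan products. For $b \ge 1$, let $v^\eps_\lambda = \bigotimes_i v^{\eps_i}_\lambda$, and for $\xi \in (V^\eps_\lambda)^*$, put
\[
\phi_\xi(g,t) = \la \xi, g \cdot v^\eps_\lambda(t) \ra \qquad (g \in G^b).
\]
These functions lie in $E_\lambda$, and they have no common zero. Those of weight $\lambda + \mu$ are linear combinations of products of those of weights $\lambda$ and $\mu$.

\subsection{Cohomology of line bundles}

Let $Z = \tG \times_T \cdots \times_T \tG$, with $b$ factors. The structure map of the $i$-th factor is $\tau$ if $\eps_i = +$, and $w_0 \circ \tau$ if $\eps_i = -$. The variety $Z$ is smooth over $T$ with irreducible fibers, and it contains $X_T$ as an open subset. Let $Z_\irr = Z \smallsetminus X_T$. This set meets each fiber of $Z \to T$ in a proper closed subset, which is empty over $T_\reg$. It follows that
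\begin{equation}\label{eqn:codim}
\begin{minipage}{4in}
$Z_\irr$ has codimension at least $2$ in $Z$, and each of its components of codimension $2$ dominates a root divisor.
\end{minipage}
\end{equation}

By~\S\ref{ss:weights}, $\cE_\lambda \otimes_{R_\lambda} \C[T]$ is the line bundle on $X_T$ associated with the $J_T$-torsor $M_T$ and the character $\lambda \circ j$. For $b \ge 1$, it is generated by the $\phi_\xi$. By Lemma~\ref{lem:eigenvector}, the morphism defined by these sections is the restriction of the natural map $Z \to \cB^b \to \mathbb{P}(V^\eps_\lambda)$. Our line bundle is therefore the restriction of the globally generated line bundle $\cL_\lambda$ on $Z$ obtained by pulling back $\cO(1)$. Thus,
\begin{equation}\label{eqn:coh-compare}
H^i(X,\cE_\lambda) \otimes_{R_\lambda} \C[T] \cong H^i(X_T, \cL_\lambda),
\qquad
E_\lambda \otimes_{R_\lambda} \C[T] \cong \Gamma(Z,\cL_\lambda).
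\end{equation}

\begin{lem}\label{lem:kunneth}
We have $H^i(Z,\cL_\lambda) = 0$ for $i > 0$. Multiplication of functions induces an isomorphism
\[
E^{\eps_1}_\lambda \otimes_{R_\lambda} \cdots \otimes_{R_\lambda} E^{\eps_b}_\lambda \simto E^\eps_\lambda.
\]
\end{lem}
For $b = 0$, the second assertion says that $E^\varnothing_\lambda$ is freely generated by $\lambda \circ j$, which is clear.
\begin{proof}
The map $\tG \to G$ is projective and generically finite, and $\tG$ has trivial canonical bundle. For $b = 1$, the vanishing is thus a case of the relative Kawamata--Viehweg theorem~\cite[\S2.5]{km}. A \v{C}ech complex for $\cL_\lambda$ on $\tG$ is then a finite right resolution of $\Gamma(\tG,\cL_\lambda)$ by flat $\C[T]$-modules, so $\Gamma(\tG,\cL_\lambda)$ is flat. The K\"unneth formula over $T$ now gives the vanishing for all $b$. It also shows that the displayed map becomes an isomorphism after the faithfully flat extension $R_\lambda \subset \C[T]$.
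\end{proof}

Let us call an $R$-module $N$ \emph{pure} if the map $N \to \prod_\fp N_\fp$ is injective, where $\fp$ runs over the root primes. Submodules and extensions of pure modules are pure.

\begin{prop}\label{prop:pure}
For every $\lambda \in \bXp$, the $R$-module $H^1(X,\cE_\lambda)$ is pure.
\end{prop}
\begin{proof}
By~\eqref{eqn:coh-compare}, it is enough to treat $H^1(X_T,\cL_\lambda)$. Since $H^1(Z,\cL_\lambda) = 0$, this module embeds in the local cohomology group $H^2_{Z_\irr}(Z,\cL_\lambda)$.

As $Z$ is smooth, the sheaf $\cH^i_S(\cL_\lambda)$ vanishes whenever $i$ is less than the codimension of the closed subset $S$. Put $\cH = \cH^2_{Z_\irr}(\cL_\lambda)$. In view of~\eqref{eqn:codim}, we have $H^2_S(Z,\cL_\lambda) = \Gamma_S(Z,\cH)$ for every closed $S \subset Z_\irr$. In particular, $H^2_{Z_\irr}(Z,\cL_\lambda) = \Gamma(Z,\cH)$, and $\cH$ has no nonzero section supported in codimension at least $3$. A section of $\cH$ is therefore zero as soon as it vanishes at the generic points of the components of $Z_\irr$ of codimension $2$. By~\eqref{eqn:codim}, these points lie over root primes.
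\end{proof}

\subsection{Generation by matrix coefficients}

The next result is a multiplicative relative of Broer's theorem that the sections of a dominant line bundle on $T^*\cB$ are generated in degree zero~\cite{broer}. Its proof uses the following form of Koll\'ar's vanishing theorem, due to Ambro and Fujino~\cite[Theorem~6.3]{fujino}. \emph{Let $S$ be a smooth variety with a reduced simple normal crossing divisor $\Delta$, and let $f: S \to S'$ be a projective morphism, where $S'$ is projective over an affine variety. If $\cL$ is an ample line bundle on $S'$, then $H^i(S', f_*\cO_S(K_S + \Delta) \otimes \cL) = 0$ for $i > 0$.}

\begin{prop}\label{prop:generation}
Let $b \ge 1$, and let $\C[G^b]$ act on $E_\lambda$ through the moment map. Then $E_\lambda$ is generated as a $\C[G^b]$-module by the functions $\phi_\xi$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:kunneth}, we may assume that $b = 1$. Let $G/P \subset \mathbb{P}(V^\eps_\lambda)$ be the closed orbit, and let $\tG_P = \{ (x,P') \mid x \in P' \} \subset G \times G/P$. This variety is smooth, and $\tG \to \tG_P$ is proper and surjective of degree $|W_\lambda|$. On $X_T \subset \tG$, this map is $W_\lambda$-invariant, because $v^\eps_\lambda$ is. So the function field of $\tG_P$ is the field of $W_\lambda$-invariants in that of $X_T$.

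For $f \in E_\lambda$, the ratios $f/\phi_\xi$ are $W_\lambda$-invariant. Thus, $f$ is a rational section of $\cO(1)$ on $\tG_P$. It is regular, since by~\eqref{eqn:coh-compare} its pullback to $\tG$ is. The sections of $\cO(1)$ on $G \times G/P$ are $\C[G] \otimes (V^\eps_\lambda)^*$, so it suffices to prove that
\begin{equation}\label{eqn:ideal-van}
H^1(G \times G/P, \mathcal{I}(1)) = 0,
\end{equation}
where $\mathcal{I}$ is the ideal sheaf of $\tG_P$.

Choose a reduced expression for $w_0$, of length $N$. Let $\hat\cB \subset \cB^{N+1}$ be the corresponding Bott--Samelson variety of galleries $(y_0, \ldots, y_N)$. The map $(y_0,y_N): \hat\cB \to \cB \times \cB$ is birational. The loci $y_{k-1} = y_k$ form a simple normal crossing divisor $\partial$, and twice $K_{\hat\cB} + \partial$ is linearly equivalent to the pullback of $K_{\cB \times \cB}$; more precisely, $K_{\hat\cB} + \partial$ is the pullback of the square root of $K_{\cB \times \cB}$ (see~\cite[\S2.2]{bk}).

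Let $S_0$ be the base change of $\hat\cB$ along the smooth map $G \times \cB \to \cB \times \cB$, $(x,y) \mapsto (y,xy)$. Under this map, the square root of $K_{\cB\times\cB}$ pulls back to $K_\cB$, while the relative canonical class is $-K_\cB$. Hence $K_{S_0} + \partial \sim 0$. The intersection of all $N$ components of $\partial$ in $S_0$ is $\tG$.

Let $S$ be the blow-up of $S_0$ along $\tG$, with exceptional divisor $Q$, and let $\Delta$ be the strict transform of $\partial$. (If $N = 1$, then $S = S_0$, $Q = \partial$, and $\Delta = 0$.) Then $K_S + \Delta \sim -Q$. The projection $f: S \to G \times G/P$ satisfies $f_*\cO_S = \cO_{G \times G/P}$ and $f(Q) = \tG_P$, so $f_*\cO_S(-Q) = \mathcal{I}$. The vanishing theorem quoted above gives~\eqref{eqn:ideal-van}.
\end{proof}

\section{Leading terms and finite generation}
\label{sect:leading}

We now filter $A$ according to which components of a function are nonzero, and we show that the subquotients are precisely the modules $E_\lambda$.

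\subsection{The leading term of a function}

Let $\Pi \subset \bXp$ be a finite subset that is closed under passing to smaller dominant weights. We call such a set an \emph{ideal}. Let $\cA_\Pi \subset \Phi_*\cO_M$ be the quasicoherent subsheaf of functions $f$ such that $f_\nu = 0$ for $\nu \notin W\Pi$, and let $A_\Pi = \Gamma(X,\cA_\Pi)$. The ring $A$ is the directed union of the $A_\Pi$. For the ideal generated by $\mu$, we write $A_{\le\mu}$.

\begin{lem}\label{lem:pole}
Let $\mu$ be a maximal element of $\Pi$. The formula $\sigma_\mu(f) = \delta_\mu f_\mu$ defines an $\cO_X$-linear map $\sigma_\mu: \cA_\Pi \to \cE_\mu$, whose kernel is $\cA_{\Pi \smallsetminus \{\mu\}}$.
\end{lem}
\begin{proof}
Since $w(f_\mu) = f_{w\mu}$, the function $\delta_\mu f_\mu$ is $W_\mu$-invariant, and the kernel is as claimed. It remains to show that $\delta_\mu f_\mu$ has no pole over the generic point of a root divisor $D$, say with root $\alpha$.

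The center of $G$ is contained in $J$. After projecting to one of its eigenspaces, we may assume that the weights of all components of $f$ lie in the set $\Theta$ of elements of $W\Pi$ congruent to $\mu$ modulo the root lattice. The function
\[
\prod_{\nu \in \Theta \smallsetminus \{\mu\}} (\theta - e^\nu) f = \prod_{\nu \in \Theta \smallsetminus \{\mu\}} (e^\mu - e^\nu) \cdot f_\mu
\]
is regular. By maximality of $\mu$, we have $\mu + k\alpha \notin \Theta$ for $k > 0$. Applying $s_\alpha$, we see that $\mu - k\alpha \notin \Theta$ for $k > \la\mu,\alpha^\vee\ra$. By~\eqref{eqn:val}, the product on the right-hand side has valuation at most $\la \mu,\alpha^\vee\ra$ in $\cO_D$. This is the valuation of $\delta_\mu$.
\end{proof}

For $f \in A_{\le\lambda}$ and $f' \in A_{\le\mu}$, we clearly have
\begin{equation}\label{eqn:mult}
ff' \in A_{\le\lambda+\mu} \qquad\text{and}\qquad \sigma_{\lambda+\mu}(ff') = \sigma_\lambda(f)\sigma_\mu(f').
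\end{equation}

Suppose that $b \ge 1$, and let $h_i$ denote the action of $h$ on the $i$-th tensor factor of $V^\eps_\mu$. Put
\[
N_\mu = \{ v \in V^\eps_\mu \otimes R \mid h_1^{\eps_1}v = \cdots = h_b^{\eps_b}v \}.
\]
By~\eqref{eqn:A-explicit}, the $G^b$-equivariant maps $(V^\eps_\mu)^* \to A$ are exactly those of the form
\[
\xi \mapsto f_{\xi,v}, \qquad f_{\xi,v}(g,c) = \la \xi, g \cdot v(c)\ra, \qquad v \in N_\mu.
\]
They take values in $A_{\le\mu}$. Over the function field of $T$, write $v = \sum v_\nu$, where $h_i^{\eps_i}v_\nu = e^\nu v_\nu$. There is a rational function $\ell(v)$ such that
\begin{equation}\label{eqn:ell}
v_\mu = \ell(v)\, \delta_\mu^{-1} v^\eps_\mu, \qquad\text{and hence}\qquad \sigma_\mu(f_{\xi,v}) = \ell(v)\phi_\xi.
\end{equation}
Since the $\phi_\xi$ have no common zero, Lemma~\ref{lem:pole} shows that $\ell(v) \in R_\mu$. We thus have an $R$-linear map $\ell: N_\mu \to R_\mu$.

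\subsection{Calculations in semisimple rank one}

In the next two lemmas, $D$ is a root divisor with root $\alpha$, and $\fm$ is the maximal ideal of $\cO_D$. We denote by $t \in T(\cO_D)$ the tautological point, and by $x_\beta$ the root subgroup of a root $\beta$.

\begin{lem}\label{lem:normal-form}
The pair $(h(t),B_t)$ is conjugate under $G(\cO_D)$ to $(t\,x_\alpha(a), B)$ for some unit $a \in \cO_D$.
\end{lem}
\begin{proof}
Since $G \to \cB$ is locally trivial, we can conjugate the pair to $(tu,B)$ with $u \in U(\cO_D)$. Write $u$ as a product of root elements, ordered by height. Conjugation by $x_\beta(c)$ adds $(e^{-\beta}-1)c$ to the $\beta$-coordinate of $u$, and otherwise affects only coordinates of greater height. By~\eqref{eqn:val}, we can therefore successively remove all coordinates other than that of $\alpha$. The remaining coordinate is a unit, because $h(t)$ is regular modulo $\fm$, while $t$ is not.
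\end{proof}

\begin{lem}\label{lem:local}
For $b \ge 1$, the map $\ell: N_\mu \otimes_R \cO_D \to R_\mu \otimes_R \cO_D$ is surjective.
\end{lem}
\begin{proof}
Embed $R_\mu \otimes_R \cO_D$ in $\bigoplus_{\nu \in W\mu} \cO_D$ by sending $u \otimes 1$ to the tuple whose entry at $w\mu$ is $w(u)$. As $s_\alpha$ fixes $D$ pointwise, the image is contained in
\[
\Lambda = \{ (u_\nu) \mid \text{$u_\nu \equiv u_{s_\alpha\nu} \bmod \fm$ for all $\nu$} \}.
\]
The colength of $\Lambda$ is the number of two-element orbits of $s_\alpha$ on $W\mu$. It suffices to show that the colength of the image of $\ell$ is no larger.

By flatness, $N_\mu \otimes_R \cO_D$ is the set of $v \in V^\eps_\mu \otimes \cO_D$ on which all $h_i^{\eps_i}$ agree. By~\eqref{eqn:ell}, the entry of $\ell(v)$ at $w\mu$ is the coefficient of $v_{w\mu}$ with respect to $w(\delta_\mu)^{-1}w(v^\eps_\mu)$. Here $W$ acts on scalars only. Note that $w(v^\eps_\mu)$ is a primitive vector, and that $w(\delta_\mu)$ has valuation $|\la w\mu,\alpha^\vee\ra|$.

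By Lemma~\ref{lem:normal-form}, we may assume that $h = t\,x_\alpha(a)$. Let $L$ be the subgroup generated by $T$ and the root subgroups of $\pm\alpha$. Fix $\nu \in W\mu$ with $n = \la\nu,\alpha^\vee\ra \ge 0$, and put
\[
a_k = e^{\nu - k\alpha} \quad (0 \le k \le n), \qquad P(x) = \prod_{k=0}^n (x - a_k).
\]
The weight space of $\pm\nu$ in $V^\pm_\mu$ generates an irreducible $L$-submodule $C^\pm$ of dimension $n+1$. Modulo $\fm$, the element $h^{\pm 1}$ acts on $C^\pm$ with a single Jordan block. Therefore
\[
C^\pm \otimes \cO_D \cong \cO_D[x]/(P),
\]
with $h^{\pm 1}$ acting as $x$. Under this identification, $y_k = P(x)/(x - a_k)$ is a primitive eigenvector with eigenvalue $a_k$. For $F \in \cO_D[x]$, consider
\[
v_F = \sum_{k=0}^n \frac{F(a_k)}{P'(a_k)}\; y_k \otimes \cdots \otimes y_k.
\]
All $h_i^{\eps_i}$ agree on $v_F$. Moreover, $v_F$ has no denominators. Indeed, $y_k$ is the value at $u = a_k$ of the polynomial $(P(x)-P(u))/(x-u)$. And for any polynomial $H(u)$, Lagrange interpolation shows that $\sum_k H(a_k)/P'(a_k)$ is the coefficient of $u^n$ in the remainder of $H$ modulo the monic polynomial $P$. Thus, $v_F \in N_\mu \otimes_R \cO_D$.

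Among the weights $\nu - k\alpha$, only $\nu$ and $s_\alpha\nu$ lie in $W\mu$. By~\eqref{eqn:val}, $P'(a_0)$ and $P'(a_n)$ have valuation $n$. So the entries of $\ell(v_F)$ at $\nu$ and $s_\alpha\nu$ are $F(a_0)$ and $F(a_n)$, up to units independent of $F$, and all other entries vanish. As $F$ varies, we obtain all of $\cO_D$ if $n = 0$. If $n > 0$, we obtain a submodule of $\cO_D^2$ of colength one, since $a_0 - a_n$ is a uniformizer. Summing over the orbits of $s_\alpha$ gives the required bound.
\end{proof}

\subsection{Lifting leading terms}

We begin with the case of a single leg, which settles the question at the level of sheaves.

\begin{lem}\label{lem:one-leg}
Let $\mu \in \bXp$.
\begin{enumerate}
\item The pairing $\la v^-_\mu, v^+_\mu\ra$ is the product of $\delta_\mu$ and a unit of $R_\mu$.\label{it:unit}
\item For every $\eps$, and every ideal $\Pi$ in which $\mu$ is maximal, the map of sheaves $\sigma_\mu: \cA_\Pi \to \cE_\mu$ is surjective.\label{it:sheaf}
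\end{enumerate}
\end{lem}
\begin{proof}
Let $I$ be the image of the map $V(\mu) \otimes R \to R_\mu$ given by $v \mapsto \la v^-_\mu, v\ra$. By Proposition~\ref{prop:generation}, $I$ is also the image of $E^-_\mu$ under evaluation at $g = 1$, so it is an ideal of $R_\mu$. Since $v^-_\mu$ vanishes nowhere, $I = R_\mu$.

Now take $\eps = (+)$. Then $N_\mu = V(\mu) \otimes R$, and the component $v_\mu$ of a vector $v$ is $\la v^-_\mu,v\ra \la v^-_\mu,v^+_\mu\ra^{-1} v^+_\mu$. Hence the image of $\ell$ is $uR_\mu$, where $u = \delta_\mu/\la v^-_\mu,v^+_\mu\ra$. In particular, $u \in R_\mu$. This function has no zero on $T_\reg$, and by Lemma~\ref{lem:local} it does not vanish along any root divisor. It is therefore a unit. This proves~\eqref{it:unit}.

It also shows that $\ell$ is surjective for $\eps = (+)$. By Proposition~\ref{prop:generation}, $\sigma_\mu$ is then surjective on global sections. Since $X_+$ is quasi-affine, part~\eqref{it:sheaf} follows in this case. For general $\eps$, observe that $\sigma_\mu$ is defined for any $J$-torsor over a smooth $\fc$-scheme, compatibly with smooth base change. The scheme $M_\eps \times_\fc M_+$ is smooth and surjective over both $X_\eps$ and $X_+$, and both torsors become trivial on it. The general case follows.
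\end{proof}

\begin{thm}\label{thm:lift}
Let $\Pi$ be an ideal, let $\mu \in \Pi$ be maximal, and let $\Pi' = \Pi \smallsetminus \{\mu\}$. For every $\eps$, the sequence
\[
0 \to A_{\Pi'} \to A_\Pi \xrightarrow{\sigma_\mu} E_\mu \to 0
\]
is exact.
\end{thm}
\begin{proof}
By Lemmas~\ref{lem:pole} and~\ref{lem:one-leg}, we have a short exact sequence of sheaves $0 \to \cA_{\Pi'} \to \cA_\Pi \to \cE_\mu \to 0$. If $b = 0$, then $X$ is affine, and we are done. For $b \ge 1$, we prove by induction on the size of $\Pi$ that the theorem holds and that $H^1(X,\cA_\Pi)$ is pure. For $\Pi = \varnothing$, there is nothing to prove.

The cokernel of $\sigma_\mu: A_\Pi \to E_\mu$ embeds in $H^1(X,\cA_{\Pi'})$, so it is pure. Let $\fp$ be a root prime. By Lemma~\ref{lem:local} and faithful flatness, the image of $\ell$ contains an element $u \in R \smallsetminus \fp$. By~\eqref{eqn:ell} and Proposition~\ref{prop:generation}, $u$ annihilates $\cok \sigma_\mu$. Thus, $\cok\sigma_\mu$ is a pure module that vanishes at every root prime, so it is zero.

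It follows that the sequence
\[
0 \to H^1(X,\cA_{\Pi'}) \to H^1(X,\cA_\Pi) \to H^1(X,\cE_\mu)
\]
is exact. By Proposition~\ref{prop:pure}, its middle term is pure.
\end{proof}

The following statement contains Theorem~\ref{thm:intro-sing}\eqref{it:gen}.

\begin{cor}\label{cor:fg}
Let $b \ge 1$. There are vectors $v_k \in N_{\varpi_k}$ with $\ell(v_k) = 1$, for $1 \le k \le r$. The algebra $A_\eps$ is generated by $\Phi^*\C[G^b]$ and the functions $f_{\xi,v_k}$. In particular, $Y_\eps$ is of finite type.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:lift} and complete reducibility, the $G^b$-equivariant map $\xi \mapsto \phi_\xi$ lifts to $A_{\le\varpi_k}$. This gives $v_k$. Let $A'$ be the subalgebra generated by the indicated functions. By~\eqref{eqn:mult}, the $\C[G^b]$-module $\sigma_\mu(A' \cap A_{\le\mu})$ contains all $\phi_\xi$ of weight $\mu$. By Proposition~\ref{prop:generation}, it equals $E_\mu$. Induction on $\Pi$ now shows that $A_\Pi \subset A'$ for every ideal $\Pi$.
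\end{proof}

\section{The main result}
\label{sect:main}

This section is devoted to the proof of the following more explicit form of Theorem~\ref{thm:intro-main}. Let $\mathsf{d} = \prod_\alpha (1-e^\alpha) \in R$ be the discriminant, the product being over all roots.

\begin{thm}\label{thm:main}
There is a symmetric monoidal functor $\eta_G: \Cob \to \QH$ that sends the circle to $G$, and the connected cobordism of genus zero with legs $\eps$ to $Y_\eps$. The value of $\eta_G$ on the connected cobordism of genus $\gamma$ with legs $\eps$ is $\Spec A_{\gamma,\eps}$, where $A_{\gamma,\eps}$ is a finitely generated subalgebra of $A_\eps$ with the induced quasi-Hamiltonian structure. Moreover, $A_{\gamma,\eps}[\mathsf{d}^{-1}] = A_\eps[\mathsf{d}^{-1}]$.
\end{thm}

We first work out the effect of sewing on leading terms.

\begin{lem}\label{lem:pairing}
If $\lambda \ne \mu$, then $(E^+_\lambda \otimes_{\C[G]} E^-_\mu)^G = 0$. If $\lambda = \mu$, the map $f \otimes f' \mapsto f|_{g=1} \cdot f'|_{g=1}$ induces a bijection
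\[
(E^+_\mu \otimes_{\C[G]} E^-_\mu)^G \simto \delta_\mu R_\mu.
\]
In particular, the two actions of $R_\mu$ on the left-hand side coincide.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:generation}, the module in question is a quotient of
\[
(V(\lambda)^* \otimes E^-_\mu)^G \cong \{ v \in V(\lambda)^* \otimes R_\mu \mid h^{-1}v = e^\mu v \}.
\]
This vanishes unless $\mu \le \lambda$. Exchanging the roles of the two factors, we obtain the first assertion. For $\lambda = \mu$, the displayed module is $R_\mu v^-_\mu$, and the map in the statement sends the image of $uv^-_\mu$ to $u\la v^-_\mu, v^+_\mu\ra$. The bijectivity now follows from Lemma~\ref{lem:one-leg}\eqref{it:unit}. The last assertion holds because the map is linear for both actions.
\end{proof}

For any $\eps$, setting the new coordinate equal to $1$ defines a $J$-equivariant embedding $\iota: M_\eps \to M_{(\pm,\eps)}$. On its image, the moment map of the new leg equals $h$. Pullback along $\iota$ preserves components, so it commutes with the maps $\sigma_\mu$. In terms of Lemma~\ref{lem:kunneth}, it acts on $E^\pm_\mu \otimes_{R_\mu} E^\eps_\mu$ by evaluating the first factor at $g = 1$.

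\begin{prop}\label{prop:sew}
For any sequences $\eps$ and $\eps'$, there is an isomorphism
\[
\big(A_{(+,\eps)} \otimes_{\C[G]} A_{(-,\eps')}\big)^G \simto A_{\eps\eps'}
\]
of algebras, compatible with the quasi-Hamiltonian structures. Here the reduction is taken along the first leg of each factor.
\end{prop}
\begin{proof}
Write $A$, $A'$, and $A''$ for the three algebras, in the order in which they appear. Let $N = M_{(+,\eps)} \times_G M_{(-,\eps')}$. Every point of $N$ has the form $(g\iota(m), g\iota(m'))$ with $g \in G$ and $(m,m') \in M_\eps \times_\fc M_{\eps'}$, and the pair $(m,m')$ is unique up to the antidiagonal action of $J$. In this way, $N$ is the quotient of $G \times (M_\eps \times_\fc M_{\eps'})$ by a free action of $J$. By~\eqref{eqn:concat}, we obtain a $G$-torsor $q: N \to M_{\eps\eps'}$. Restricting invariant functions to $N$ gives a homomorphism
\[
\rho: (A \otimes_{\C[G]} A')^G \to A'', \qquad \textstyle\sum f \otimes f' \mapsto \sum \iota^*f \cdot \iota^*f'.
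\]
It is compatible with the remaining actions and moment maps. On $N$, the terms of~\eqref{eqn:form} that belong to the two sewn legs cancel, so the $2$-form of the product restricts to $q^*\omega_{\eps\eps'}$. By Lemma~\ref{lem:bracket}, $\rho$ preserves brackets.

It remains to show that $\rho$ is bijective. For an ideal $\Pi$, put $C_\Pi = (A_\Pi \otimes_{\C[G]} A'_\Pi)^G$. The domain of $\rho$ is the direct limit of the $C_\Pi$, and $\rho$ maps $C_\Pi$ to $A''_\Pi$. We show by induction on $\Pi$ that $C_\Pi \to A''_\Pi$ is bijective.

Let $\mu \in \Pi$ be maximal, and let $\Pi' = \Pi \smallsetminus \{\mu\}$. The functor $({-} \otimes_{\C[G]} {-})^G$ is right exact in each variable. By Theorem~\ref{thm:lift} and Lemma~\ref{lem:kunneth}, the module $A_\Pi$ has a filtration with subquotients $E^+_\lambda \otimes_{R_\lambda} E^\eps_\lambda$ for $\lambda \in \Pi$, and similarly for $A'_\Pi$. By Lemma~\ref{lem:pairing}, the functor kills any pair of subquotients with different weights. We therefore have an exact sequence
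\begin{equation}\label{eqn:C-seq}
C_{\Pi'} \to C_\Pi \xrightarrow{\sigma_\mu \otimes \sigma_\mu} \big(E^{(+,\eps)}_\mu \otimes_{\C[G]} E^{(-,\eps')}_\mu\big)^G \to 0.
\end{equation}
By Lemmas~\ref{lem:pairing} and~\ref{lem:kunneth}, the rule $e \otimes e' \mapsto \delta_\mu^{-1}\, \iota^*e \cdot \iota^*e'$ defines a bijection $\bar\rho$ from the last term of~\eqref{eqn:C-seq} onto $E^\eps_\mu \otimes_{R_\mu} E^{\eps'}_\mu \cong E^{\eps\eps'}_\mu$.

Let $c = \sum f \otimes f' \in C_\Pi$. Since $\rho(c)$ is invariant under the antidiagonal action of $J$, its $\mu$-component is $\sum \iota^*f_\mu \cdot \iota^*f'_\mu$. In other words,
\[
\sigma_\mu(\rho(c)) = \delta_\mu^{-1} \sum \iota^*\sigma_\mu(f) \cdot \iota^*\sigma_\mu(f') = \bar\rho\big((\sigma_\mu \otimes \sigma_\mu)(c)\big).
\]
Thus, $\rho$ and $\bar\rho$ map~\eqref{eqn:C-seq} to the short exact sequence of Theorem~\ref{thm:lift} for $A''$. The two outer maps are bijective, and hence so is the middle one.
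\end{proof}

Next, we sew a surface to itself. Let $\tilde\eps$ be obtained from $\eps$ by adjoining $\gamma$ pairs of legs $(+,-)$, and let $A_{\gamma,\eps}$ be the reduction of $A_{\tilde\eps}$ along all these pairs.

\begin{prop}\label{prop:handles}
There is an injective homomorphism $A_{\gamma,\eps} \to A_\eps$, compatible with the quasi-Hamiltonian structures, that becomes an isomorphism after inverting $\mathsf{d}$.
\end{prop}
\begin{proof}
Let $N \subset M_{\tilde\eps}$ be the reduced locus on which the moment maps agree within each new pair. Each of its points has a representative in which the two coordinates of each new pair are equal. This identifies $N$ with the fiber product over $\fc$ of $M_\eps$ and $\gamma$ copies of $G_\reg$. In particular, $N$ is smooth, and the fibers of the smooth projection $q: N \to M_\eps$ are the $G^\gamma$-orbits. Setting the new coordinates equal to $1$ gives a section $\iota$ of $q$. By~\eqref{eqn:form}, we have $\omega_{\tilde\eps}|_N = q^*\omega_\eps$. By Lemma~\ref{lem:bracket}, $\iota^*: A_{\gamma,\eps} \to A_\eps$ respects the quasi-Hamiltonian structures.

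Reduction along the new pairs is a right exact functor on equivariant modules. Let $C_\Pi$ be its value on $(A_{\tilde\eps})_\Pi$. By Lemmas~\ref{lem:kunneth} and~\ref{lem:pairing}, $\iota^*$ identifies its value on $E^{\tilde\eps}_\mu$ with $\delta_\mu^\gamma E^\eps_\mu$. Theorem~\ref{thm:lift} therefore gives exact sequences
\[
C_{\Pi'} \to C_\Pi \to \delta_\mu^\gamma E^\eps_\mu \to 0,
\]
which $\iota^*$ maps to the short exact sequences of that theorem for $A_\eps$. On the last terms, this map is the inclusion $\delta_\mu^\gamma E^\eps_\mu \subset E^\eps_\mu$. It is injective, and it is bijective after inverting $\mathsf{d}$. By induction, $C_\Pi \to (A_\eps)_\Pi$ has the same two properties.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:fg}, each $Y_\eps$ is a morphism in $\QH$. Symmetric monoidal functors out of $\Cob$ correspond to commutative Frobenius objects in the target~\cite[\S3.6]{kock}. We equip $G$ with the unit $Y_+$, the counit $Y_-$, the product $Y_{(-,-,+)}$, and the coproduct $Y_{(-,+,+)}$.

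Commutativity and cocommutativity hold because the construction of $Y_\eps$ is symmetric in the legs. In each of the remaining axioms (unit, counit, associativity, coassociativity, and the Frobenius relation), each side is either the identity or the result of sewing two of the generating morphisms along a single leg. By Proposition~\ref{prop:sew} and~\eqref{eqn:cylinder}, both sides are isomorphic to $Y_\eps$, where $\eps$ is the sequence of external legs. This yields the functor $\eta_G$.

A connected cobordism of genus $\gamma$ is sewn from generating pieces along the edges of a connected graph with first Betti number $\gamma$. Perform the reductions along a spanning tree first. By Proposition~\ref{prop:sew}, the result is $Y_{\tilde\eps}$. The remaining $\gamma$ reductions produce $\Spec A_{\gamma,\eps}$, to which Proposition~\ref{prop:handles} applies.
\end{proof}

Theorem~\ref{thm:intro-main} follows. Indeed, $A_{\gamma,\eps}$ is a domain, and $\Spec A_\eps[\mathsf{d}^{-1}]$ is the part of $M_\eps$ lying over the regular semisimple classes, which is nondegenerate.

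\begin{rmk}
One may prefer to let a central quotient $G/\Gamma$ act, such as the adjoint group, while moment maps still take values in $G$. The disc is then sent to $(G/\Gamma) \times \Sigma$, and $M_\eps$ is replaced by its quotient by the finite subgroup $\Gamma \subset J$. Theorem~\ref{thm:main} holds in this setting as well: take $\Gamma$-invariants in Corollary~\ref{cor:fg} and in Propositions~\ref{prop:sew} and~\ref{prop:handles}.
\end{rmk}

\section{Singularities}
\label{sect:sing}

Assume that $b \ge 1$. Since $M$ is smooth and quasi-affine, the variety $Y$ is normal and contains $M$ as a dense open subset. Its dimension is $b\dim G - (b-2)r$. The complement of $M$ has codimension at least $2$, because $\C[Y] = \C[M]$.

The smooth map $X \to \fc$ has a nowhere vanishing relative top form $\Omega_{X/\fc}$, since $G$ and $\fc$ have trivial canonical bundles. A trivialization of the line bundle $\det \Lie J$ on $\fc$ gives a nowhere vanishing relative top form $\Omega_{M/X}$ on the torsor $M \to X$. Together with a volume form $\Omega_\fc$ on $\fc$, these define a volume form
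\[
\Omega = \Omega_{M/X} \wedge \Omega_{X/\fc} \wedge \Omega_\fc
\]
on $M$. In particular, the canonical divisor of $Y$ is trivial. We will show that $\Omega$ is locally square integrable on $Y$.

Recall that over $T_\reg$, the map $M_T \to Z$ is a $T$-torsor. Let $dz/z$ be an invariant top form along its fibers.

\begin{lem}\label{lem:volume}
Over $T_\reg$, the pullback of $\Omega$ to $M_T$ equals $(dz/z) \wedge \Omega_Z$, where $\Omega_Z$ is a top form that is regular on all of $Z$.
\end{lem}
\begin{proof}
Let $dt/t$ be an invariant top form on the base $T$, and write the pullback of $\Omega_\fc$ as $u_1\, dt/t$. Let $u_2 \in \C[T]$ be the determinant of $dj: \Lie J_T \to \Lie T \otimes \C[T]$. The formula holds with
\[
\Omega_Z = (u_1/u_2)\, \Omega_{X/\fc} \wedge dt/t.
\]
The form $\Omega_{X/\fc} \wedge dt/t$ is regular on $X_T$, and hence on $Z$, by~\eqref{eqn:codim}. The function $u_2$ is invertible on $T_\reg$. It remains to check that $u_1/u_2$ has no pole along a root divisor $D$.

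The map $T \to \fc$ is ramified along $D$, so $u_1$ vanishes there. Next, put $h(t)$ in the form $t\,x_\alpha(a)$ of Lemma~\ref{lem:normal-form}, and let $\mathsf{e}_\alpha = dx_\alpha(1)$. The Lie algebra of its centralizer contains $\ker(d\alpha) \subset \Lie T$, as well as the element $(e^\alpha - 1)\alpha^\vee + 2ae^\alpha\,\mathsf{e}_\alpha$. So the image of $dj$ in $\Lie T \otimes \cO_D$ has colength at most one, and $u_2$ vanishes to order at most one along $D$.
\end{proof}

\begin{prop}\label{prop:L2}
For every compact subset $C \subset Y(\C)$, we have $\int_{C \cap M} |\Omega|^2 < \infty$.
\end{prop}
\begin{proof}
Let $M^\circ$ be the part of $M_T$ over $T_\reg$, and let $\tilde C$ be the preimage of $C$ in $M^\circ$. It suffices to bound the integral over $\tilde C$. Since $Z$ is proper over $G^b$, the image of $\tilde C$ lies in a compact subset $C' \subset Z(\C)$.

The variety $M^\circ$ is a $T$-torsor over an affine variety, and its coordinate ring is $(A \otimes_R \C[T])[\mathsf{d}^{-1}]$. For each weight $\nu$, we can therefore find functions $f_k$ of weight $\nu$ and $f'_k$ of weight $-\nu$ on $M^\circ$ such that $\sum f_kf'_k = 1$. On $\tilde C$, each of them is bounded by a constant times a negative power of $|\mathsf{d}|$. For $z \in T$ and $m \in M^\circ$, we have
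\[
e^\nu(z) = \sum_k f_k(zm) f'_k(m).
\]
Take $\nu = \pm\varpi_1, \ldots, \pm\varpi_r$. We find a constant $\kappa$ such that, whenever $m$ and $zm$ both lie in $\tilde C$,
\[
\big|\log|e^{\varpi_i}(z)|\big| \le \kappa\,\big(1 + \big|\log|\mathsf{d}(m)|\big|\big) \qquad (1 \le i \le r).
\]
Hence the Haar measure of the intersection of $\tilde C$ with a $T$-orbit is at most a constant times $(1 + |\log|\mathsf{d}||)^r$. By Lemma~\ref{lem:volume} and Fubini's theorem, $\int_{\tilde C}|\Omega|^2$ is at most a constant times
\[
\int_{C'} \big(1 + \big|\log|\mathsf{d}|\big|\big)^r\, |\Omega_Z|^2.
\]
This is finite, because $\mathsf{d}$ is a nonzero regular function on the smooth irreducible variety $Z$, so that every power of $\log|\mathsf{d}|$ is locally integrable.
\end{proof}

We can now prove Theorem~\ref{thm:intro-sing}\eqref{it:sing}, for arbitrary signs.

\begin{thm}
The variety $Y_\eps$ is Gorenstein, with canonical (and hence rational) singularities. The form $\omega_\eps$ extends to a regular $2$-form on every resolution of singularities of $Y_\eps$.
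\end{thm}
\begin{proof}
Let $Y' \to Y$ be a resolution. By Proposition~\ref{prop:L2}, the pullback of $\Omega$ is a rational top form on $Y'$ that is locally square integrable, so it has no poles. As $\Omega$ generates the canonical sheaf of $Y$, the singularities of $Y$ are canonical. They are therefore rational and Cohen--Macaulay~\cite[Theorem~5.22]{km}, and $Y$ is Gorenstein. The form $\omega_\eps$ extends from $M$ to the smooth locus of $Y$, since $Y \smallsetminus M$ has codimension at least $2$. Finally, on a variety with klt singularities, every regular form on the smooth locus extends to any resolution~\cite[Theorem~1.4]{gkkp}.
\end{proof}

\end{document}
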